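# Zero, finite or infinite: the diameter of diffeomorphism groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine when the right-invariant $W^{s,p}$ geodesic distance on $\mathrm{Diff}_0(M)$ is bounded, for $s\ge0$, $1<p<\infty$ and every closed manifold other than the non-simply-connected spherical 3-manifolds. The proof rests on two topological results. First, the fragmentation norm of every closed 4-manifold is bounded, which settles the last open dimension of the Burago–Ivanov–Polterovich problem. Second, in dimension at least 4, fragmentation with respect to every fixed open cover is bounded exactly when $\pi_1(M)$ is finite. We also find the exact range in which the geodesic distance vanishes on Hamiltonian and volume-preserving groups. On surfaces the threshold is the metric of the SQG equation.

## 1. Introduction

Let $M$ be a closed connected Riemannian manifold of dimension $n\ge2$, let $G=\mathrm{Diff}_0(M)$, and let $1<p<\infty$. The Sobolev–Slobodeckij norm of $W^{s,p}$, with $W^{s,2}=H^s$, defines the right-invariant geodesic distance
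$$d_{s,p}(\varphi_0,\varphi_1)=\inf\int_0^1\|\dot\varphi_t\circ\varphi_t^{-1}\|_{s,p}\,dt .$$
The basic question is whether the diameter of $G$ is zero, finite or infinite.

Michor and Mumford [MM] proved that $d_{0,2}\equiv0$. Bauer, Bruveris, Harms and Michor [BBHM] asked at which order this collapse stops, and answered the question for the circle. The best previous results for $s\ge0$ are these.

* The diameter is zero if and only if $s<1$ and $sp\le n$ (Jerrard–Maor [JM1, JM2]).
* It is infinite if $s\ge1+n/p$. It is finite if $M$ is a sphere and $s<1+1/p$ (Bauer–Maor [BM]).

Our first theorem covers the whole range $s<1+n/p$.

**Theorem A.**

1. *If $0\le s\le n/p$, then $(G,d_{s,p})$ has finite diameter for every $M$.*
2. *Let $n/p<s<1+n/p$.*
   * *For $n\ge4$, the diameter is finite if and only if $\pi_1(M)$ is finite.*
   * *For $n=2$, it is finite if and only if $M=S^2$.*
   * *For $n=3$, it is finite if $M=S^3$ and infinite if $\pi_1(M)$ is infinite.*

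For example, the $H^1$ metric, whose geodesic equation is EPDiff, has finite positive diameter on every closed manifold. The only case we leave undecided is part 2 for 3-manifolds with finite nontrivial fundamental group.

The proof requires two results in topology. The *fragmentation norm* $|\varphi|$ is the least number of factors needed to write $\varphi$ as a product of diffeomorphisms, each isotopic to the identity with compact support in some ball. Burago, Ivanov and Polterovich [BIP] raised the problem of its boundedness, and proved boundedness for spheres and 3-manifolds. Tsuboi [Ts1, Ts2] proved it for $n\ge5$. It fails for closed surfaces other than $S^2$; see [BHW, Bö]. Dimension four remained open.

**Theorem B.** *If $n\ge3$, and in particular if $n=4$, the fragmentation norm on $G$ is bounded.*

By [BIP, Proposition 1.15 and Theorem 1.18], it follows that $\mathrm{Diff}_0$ of every closed 4-manifold is uniformly perfect and that all its conjugation-invariant norms are bounded.

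Geodesic distances are not conjugation-invariant, and the balls in Theorem B can be arbitrarily distorted. So we need more.

**Theorem C.** *For $n\ge4$ the following are equivalent.*

1. *$\pi_1(M)$ is finite.*
2. *For every open cover of $M$ there is an $N$ such that every element of $G$ is a product of $N$ diffeomorphisms, each isotopic to the identity with compact support in a member of the cover.*

*For $n\ge5$ they are also equivalent to:*

3. *$\mathrm{Homeo}_0(M)$ is coarsely bounded: for every identity neighbourhood $\mathcal V$ there is an $N$ with $\mathcal V^N=\mathrm{Homeo}_0(M)$.*

Property 3 was known to hold for spheres and to fail when $\pi_1$ is infinite; see Mann–Rosendal [MR]. Rosendal [R, §8] describes the case of other manifolds with finite fundamental group as completely open.

Finally, we return to the vanishing question of [BBHM] for incompressible flows. Here the distance is defined by paths in the subgroup concerned, and $s\in\mathbb R$. On Hamiltonian groups it vanishes for $s=-1$ (Eliashberg–Polterovich [EP]) and for $p=2$, $s\le-\frac12$ (Bauer–Harms–Preston [BHP]). The latter authors conjectured that their result is sharp. The open range $-\frac12<s<0$ corresponds to the generalized SQG equations between SQG and Euler.

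**Theorem D.**

1. *Let $(M,\omega)$ be symplectic of dimension $2m$. If $s<0$ and $(s+1)p\le m$, then $d_{s,p}\equiv0$ on $\mathrm{Ham}(M,\omega)$. Otherwise $d_{s,p}$ is nondegenerate, even on $\mathrm{Symp}_0(M,\omega)$.*
2. *Let $n\ge3$ and let $\mu$ be a volume form. On the group of exact (flux zero) $\mu$-preserving diffeomorphisms, $d_{s,p}$ vanishes identically for $s<0$ and is nondegenerate for $s\ge0$.*

So on surfaces the $H^s$ distance is nondegenerate exactly when $s>-\frac12$, as conjectured. In higher dimensions the $H^s$ threshold is $0$.

## 2. Conventions and standard facts

For an open set $U\subset M$, let $G(U)$ be the group of time-one maps of isotopies that start at the identity and have compact support in $U$. The *support* of $f\in G(U)$ means the support of a chosen such isotopy. A *ball* is an open set diffeomorphic to $\mathbb R^n$. An *arc* is a smoothly embedded closed interval. We write $[f,g]=fgf^{-1}g^{-1}$.

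The fragmentation lemma [Ba] says that $G(U)$ is generated by the groups $G(U_i)$, for any open cover $\{U_i\}$ of $U$. Its proof gives a constant $c_0$ such that $|f|\le c_0$ on a $C^1$-neighbourhood of the identity. A compact subset of a finite disjoint union of balls lies in a single ball. Hence $|f|\le1$ when $f$ is supported in such a union.

A *length function* is a symmetric subadditive function $\nu:G\to[0,\infty)$ with $\nu(\mathrm{id})=0$. An example is $d_{s,p}(\mathrm{id},\cdot)$. Every length function satisfies
$$\nu(f)\le\nu(gfg^{-1})+2\nu(g).\tag{1}$$

Besides the Sobolev embedding theorem, we use the following standard facts [Tr1, Tr2].

* **(S1)** Multiplication by a smooth function and composition with a diffeomorphism are bounded on $W^{s,p}$, uniformly over compact smooth families.
* **(S2)** For $s\ge0$ and $0<\lambda\le1$, we have $\|\lambda u(\cdot/\lambda)\|_{s,p}\le\lambda^{1+n/p-s}\|u\|_{s,p}$ on $\mathbb R^n$.
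* **(S3)** If $0\le sp\le n$, there are $\chi\in C_c^\infty(\mathbb R^n)$, equal to $1$ near $0$, with arbitrarily small support and $W^{s,p}$ norm. As in [BBHM], one can take $N^{-1}\sum_{j=N}^{2N-1}\chi_0(2^jx)$ for a bump function $\chi_0$.

## 3. Bounded fragmentation: proof of Theorem B

In this section $n\ge3$. A *1-handlebody* is a compact $n$-dimensional submanifold of $M$ built from 0-handles and 1-handles. It need not be connected. The first lemma is a version of the displacement argument of [BIP].

**Lemma 3.1.** *If $V$ is any 1-handlebody and $\varphi\in G(\operatorname{int}V)$, then $|\varphi|\le c_1:=2c_0+1$.*

*Proof.* Write $\varphi=f_1\cdots f_r$ with each $f_i$ supported in a ball in $\operatorname{int}V$. Let $\Gamma$ be a spine of $V$: a finite graph with smooth edges whose tangents at each vertex are pairwise linearly independent.

Since $n\ge3$, there is a vector field $X$ on $M$ that is nonzero on $\Gamma$, is nowhere tangent to an edge, and at each vertex lies in no plane spanned by two edge tangents. Its flow displaces $\Gamma$ from itself for all small positive times. Otherwise $X$ would somewhere be a limit of secant directions of $\Gamma$.

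Let $F$ be a flow map for a time so short that $|F|\le c_0$ and $\Gamma,F\Gamma,\dots,F^r\Gamma$ are disjoint. Choose a neighbourhood $U$ of $\Gamma$ with $U,FU,\dots,F^rU$ disjoint. After conjugating $\varphi$, we may assume $V\subset U$. Put
$$\Phi=\prod_{i=0}^{r-1}F^i(f_{i+1}\cdots f_r)F^{-i}.$$
Computing separately on each $F^iU$ gives
$$[F,\Phi]=\varphi^{-1}\prod_{i=1}^rF^if_iF^{-i}.$$
The last product is supported in disjoint balls, and $|[F,\Phi]|\le2|F|$. ∎

Let $W\subset M$ be open, and let $A\subset W$ be a submanifold that is closed as a subset. Write $G(W;A)$ for the group of time-one maps of compactly supported isotopies of $W$ that preserve $A$ at all times.

**Proposition 3.2.** *Let $A,D\subset W$ be transverse submanifolds, closed in $W$, of dimensions $a,d\le n/2$. Every $\varphi\in G(W)$ can be written as*
$$\varphi=b\,k\,h,\qquad |b|\le c_0+2c_1,\quad k\in G(W;D),\quad h\in G(W;A).$$

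The guiding idea comes from 4-manifold topology [FQ]: finger moves can be performed before Whitney moves. We prove the version we need as a confluence property of double cosets.

*Proof.* Put $\mathcal K=G(W;D)$ and $\mathcal H=G(W;A)$. For $\psi\in G(W)$ write $[\psi]=\mathcal K\psi\mathcal H$.

**Step 1: transverse isotopies preserve the double coset.** Let $\psi_t$, $t\in[t_0,t_1]$, be a compactly supported path in $G(W)$ such that $A_t=\psi_t(A)$ is always transverse to $D$.

Its generating field splits as $X_t=Y_t+Z_t$, with $Y_t$ tangent to $D$, $Z_t$ tangent to $A_t$, and both compactly supported. Locally this is clear away from $A_t\cap D$. Near $A_t\cap D$, use coordinates depending smoothly on $t$ in which both submanifolds are coordinate subspaces. A partition of unity on $[t_0,t_1]\times W$ gives the global splitting.

The flow $k_t$ of $Y_t$ lies in $\mathcal K$ and carries $A_{t_0}$ to $A_t$. So the isotopy $\psi_{t_0}^{-1}k_t^{-1}\psi_t$ preserves $A$, and $[\psi_{t_1}]=[\psi_{t_0}]$.

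**Step 2: general position.** Compose $\varphi$ on the left with a $C^1$-small element of $G(W)$ to make $\varphi(A)$ transverse to $D$. This accounts for the term $c_0$.

Choose a compactly supported isotopy $\varphi_t$ of $W$ from the identity to $\varphi$, and put $A_t=\varphi_t(A)$. By Thom transversality we may assume two things.

* The track $A\times[0,1]\to W$ is transverse to $D$. So the preimage $\Sigma$ of $D$ is a manifold of dimension $a+d+1-n\le1$.
* If $\dim\Sigma=1$, the function $t|_\Sigma$ is Morse.

An *event* is a point of $\Sigma$ if $\dim\Sigma=0$, and a critical point of $t|_\Sigma$ if $\dim\Sigma=1$. Events are exactly the failures of transversality between $A_t$ and $D$. There are finitely many, and we may assume they occur at distinct times.

If $a+d<n-1$ there are no events, and Step 1 finishes the proof. So assume $a+d\ge n-1$. Then $a,d\ge1$.

**Step 3: moves.** A *bridge* for $\psi\in G(W)$ is an open set $B\subset W$ with coordinates $(y,w):B\cong\mathbb R\times\mathbb R^{n-1}$ in which
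$$D\cap B=\{0\}\times Q,\qquad \psi(A)\cap B=\{1\}\times P$$
for linear subspaces $P,Q\subset\mathbb R^{n-1}$. If $f\in G(B)$, we write $[\psi]\to[f\psi]$ and call this a *move*.

The moves available from $[\psi]$ do not depend on the representative. Indeed, for $k\in\mathcal K$ and $h\in\mathcal H$, the set $k(B)$ is a bridge for $k\psi h$, and $[(kfk^{-1})k\psi h]=[f\psi]$.

Suppose $g$ is the time-one map of a compactly supported isotopy of $W$ preserving both $D$ and $\psi(A)$. Then $g(B)$ is a bridge for $\psi$, and
$$[gfg^{-1}\psi]=[f\psi].\tag{2}$$

Choose $R>1$ such that $f$ is supported in $\{|y|<R,\ |w|<R\}$. Call the arc $[-R,R]\times\{0\}$ the *axis* of the move. Any cutoff of the field $-w\cdot\partial_w$ is tangent to $D$ and $\psi(A)$. By (2), the same move can therefore be realized in the bridge $\{|y|<R,\ |w|<\delta\}$ for any $\delta>0$. Thus *a move can be realized in any neighbourhood of its axis*.

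**Step 4: each event is a move or the reverse of a move.** At an event, at time $t_0$, the space $TA_{t_0}+TD$ has codimension one. Choose coordinates $(y,x,u,v)$ centred at the event such that $D=\{y=0,\ u=0\}$ and $TA_{t_0}$ is the $(x,u)$-space. Here $y\in\mathbb R$. If $a+d=n$ then $x\in\mathbb R$, and if $a+d=n-1$ the variable $x$ is absent. Locally
$$A_t=\{y=F(t,x,u),\ v=V(t,x,u)\}.$$

Replace $v$ by $v-V(t,x,u)$ and $y$ by $y-F(t,x,u)+F(t,x,0)$. The equations of $D$ are unchanged, and now $A_t=\{y=F(t,x,0),\ v=0\}$.

By Step 2, $F(t,x,0)=c(t,x)(t-t_0+q(x))$, where $c\neq0$, $q(0)=0$, and $q$ has a nondegenerate critical point at $0$. Apply the Morse lemma to $q$ and divide $y$ by $\pm c$. This gives
$$D=\{y=0,\ u=0\},\qquad A_t=\{y=x^2\pm(t-t_0),\ v=0\}.$$
These coordinates depend on $t$ through a local isotopy preserving $D$. After composing $\varphi_t$ on the left with a path in $\mathcal K$, which does not change $[\varphi_t]$, we may assume they are independent of $t$ near $t_0$. Reversing time if necessary, we take the sign to be $+$.

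Put $w=(x,u,v)$ and $B=\{|y|<\rho,\ |w|^2<\rho/2\}$ with $\rho$ small. Let $e_\tau$ be the flow of $\chi\partial_y$, where $\chi\in C_c^\infty(B)$ equals $1$ near the origin. Let $t_\pm=t_0\pm\varepsilon$ with $\varepsilon$ small.

For $t\in[t_-,t_+]$, the submanifold $e_{t_--t}(A_t)$ agrees with $A_{t_-}$ in a neighbourhood of the origin independent of $\varepsilon$. Elsewhere it is $C^1$-close to $A_{t_0}$. So it is everywhere transverse to $D$, and Step 1 gives
$$[\varphi_{t_-}]=[e_{-2\varepsilon}\varphi_{t_+}].$$

The set $B$ is a bridge for $\varphi_{t_+}$. To see this, reparametrize each $y$-interval onto $\mathbb R$, sending $0$ to $0$ and $x^2+\varepsilon$ to $1$, and expand the $w$-ball radially onto $\mathbb R^{n-1}$. Hence $[\varphi_{t_+}]\to[\varphi_{t_-}]$.

It follows that $[\mathrm{id}]$ and $[\varphi]$ are joined by a finite chain of moves and reversed moves.

**Step 5: confluence.** Consider two moves $[\psi]\to[f_1\psi]$ and $[\psi]\to[f_2\psi]$. Each axis meets $D\cup\psi(A)$ in exactly two points, one in $D\setminus\psi(A)$ and one in $\psi(A)\setminus D$.

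Since $a,d\ge1$, we can use (2) to slide these two points of the second axis off the first axis. The axes then meet only in a compact subset of the open set $W\setminus(D\cup\psi(A))$. Since $n\ge3$, an isotopy supported in that open set makes them disjoint, and (2) applies again.

Now realize the two moves in disjoint bridges $B_1,B_2$. Then $B_2$ is a bridge for $f_1\psi$, $B_1$ is a bridge for $f_2\psi$, and $f_1f_2=f_2f_1$. So
$$[f_1\psi]\to[f_1f_2\psi]\leftarrow[f_2\psi].$$

In any chain we may therefore replace a consecutive pair of arrows $\leftarrow\ \to$ by a pair $\to\ \leftarrow$. After finitely many replacements our chain has the form
$$[\mathrm{id}]\to\cdots\to z\leftarrow\cdots\leftarrow[\varphi].$$

**Step 6: conclusion.** The union of a 1-handlebody and an arc lies in the interior of another 1-handlebody. Indeed, thicken the first slightly so that its boundary is transverse to the arc and misses the endpoints. Then add thin tubes along the finitely many subarcs outside it.

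Realize the moves from $[\mathrm{id}]$ to $z$ one after another. At each stage, enlarge the current 1-handlebody to contain the new axis, and use Step 3 to realize the move in its interior. This gives $z=[f]$ with $f$ supported in the interior of a single 1-handlebody. In the same way $z=[f'\varphi]$ with $f'$ supported in the interior of a 1-handlebody.

By Lemma 3.1, $|f|,|f'|\le c_1$. Since $f'\varphi=kfh$ for some $k\in\mathcal K$ and $h\in\mathcal H$,
$$\varphi=\big(f'^{-1}\,kfk^{-1}\big)\,k\,h.\qquad∎$$

**Proof of Theorem B.** First, for any open neighbourhood $N$ of $A$ in $W$,
$$G(W;A)\subset G(N)\,G(W\setminus A).\tag{3}$$
Indeed, given an isotopy $h_t$ preserving $A$, cut off its generating field inside $N$ without changing it near $A$. The resulting flow $g_t$ agrees with $h_t$ near $A$. So $g_t^{-1}h_t$ has compact support in $W\setminus A$.

Choose a self-indexing Morse function on $M$ with a Morse–Smale gradient. Let $P^i$ be the union of the descending manifolds of dimension at most $i$. Let $Q^j$ be the union of the ascending manifolds of dimension at most $j$. These sets are compact, and $P^i\cap Q^j=\emptyset$ when $i+j<n$. Put $m=\lfloor n/2\rfloor$, and for $-1\le i,j\le m$ put
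$$W_{i,j}=M\setminus(P^i\cup Q^j),\qquad b_{i,j}=\sup\{|\varphi|:\varphi\in G(W_{i,j})\}.$$

Let $0\le i,j\le m$. Then $A=P^i\setminus P^{i-1}$ and $D=Q^j\setminus Q^{j-1}$ are transverse submanifolds of $W_{i-1,j-1}$, closed in it. Each is a finite disjoint union of Euclidean spaces, so each has a tubular neighbourhood that is a finite disjoint union of balls. Proposition 3.2 and (3) give
$$b_{i-1,j-1}\le c_0+2c_1+2+b_{i,j-1}+b_{i-1,j}.\tag{4}$$

The downward gradient flow carries each compact subset of $M\setminus Q^m$ into the open sublevel set $V$ of height $n-m-\frac12$. This connected manifold has an exhausting Morse function with finitely many critical points, all of index less than $n/2$. For such a manifold, every conjugation-invariant norm on $G(V)$ is bounded [BIP, Theorem 1.17 and the paragraph before it]. In particular $|\cdot|$ is bounded on $G(V)$, so every $b_{i,m}$ is finite. Reversing the Morse function shows that every $b_{m,j}$ is finite.

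Downward induction in (4) gives $b_{-1,-1}<\infty$. Since $W_{-1,-1}=M$, this is the theorem. ∎

## 4. From arbitrary balls to a fixed cover: proof of Theorem C

In this section $n\ge2$. Let $U_1,\dots,U_N$ be a cover of $M$ by balls, and let $\nu$ be a length function bounded on each $G(U_i)$. Let $\varepsilon$ be a Lebesgue number of the cover.

Call $f\in G$ *fine* if it is supported in a finite disjoint union of open sets of diameter less than $\varepsilon$. Grouping these sets according to the cover shows that $\nu\le C_0$ on all fine elements, for a constant $C_0$.

We say that $\nu$ has the **arc property** if there is a constant $C_1$ such that, for every finite family of disjoint arcs, some $g$ with $\nu(g)\le C_1$ maps each of the arcs to a set of diameter less than $\varepsilon$.

**Proposition 4.1.** *If $\nu$ has the arc property, then $\nu(\varphi)\le C|\varphi|$ for a constant $C$ and all $\varphi\in G$.*

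The splitting into tubes below is inspired by the strips in [JM1].

*Proof.* We must bound $\nu(f)$ for $f\in G(B)$, independently of the ball $B$. Choose coordinates $x=(x_1,x')$ on $B\cong\mathbb R^n$ in which $f$ is supported in $(-1,1)^n$. Choose $\delta$, with $1/\delta$ an integer, so small that coordinate cubes of side $2\delta$ in $[-3,3]^n$ have diameter less than $\varepsilon$ in $M$.

For $z\in\delta\mathbb Z^{n-1}\cap[-1,1]^{n-1}$ put
$$Q_z=z+(-\delta,\delta)^{n-1},\qquad T_z=(-2,2)\times Q_z .$$
Sort the tubes $T_z$ into $2^{n-1}$ classes according to $z/\delta$ modulo $2$. Tubes in the same class are disjoint.

*Claim: if $h$ is supported in the tubes of one class, then $\nu(h)\le C_2:=5C_0+2C_1$.*

Apply the arc property to the axes $[-2,2]\times\{z\}$ of these tubes, and let $g$ be the resulting element. Let $R(x')$ be a vector field compactly supported in the cubes $Q_z$ of this class. Choose it equal to $z-x'$ on concentric cubes containing the projection of the support of $h$.

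Choose $\beta_0,\beta_1$ with $\beta_0+\beta_1=1$ on $[-2,2]$, where $\beta_j$ has compact support in the union of the intervals $((i-1)\delta,(i+1)\delta)$ with $|i\delta|\le2$ and $i\equiv j\pmod 2$. The two fields $\beta_j(x_1)R(x')$ commute, and their flows are fine for all times.

Let $\sigma$ be the product of their time-$T$ maps. For large $T$, it carries the support of $h$ arbitrarily close to the axes. So $(g\sigma)h(g\sigma)^{-1}$ is fine. Since $\nu(g\sigma)\le C_1+2C_0$, the claim follows from (1).

Now choose $\rho_z\in C_c^\infty(Q_z)$ with $\sum_z\rho_z=1$ on $[-1,1]^{n-1}$. Choose $\zeta\in C_c^\infty(-2,2)$ with $\zeta(x_1)=-x_1$ on $[-1,1]$. The fields $\rho_z(x')\zeta(x_1)\partial_1$ commute. The time-$T$ map of their sum is therefore a product of $2^{n-1}$ elements covered by the claim. On $[-1,1]^n$ this map multiplies $x_1$ by $e^{-T}$.

Repeat this in each coordinate direction. We obtain $c$ with $\nu(c)\le n2^{n-1}C_2$ that equals $x\mapsto e^{-T}x$ on $[-1,1]^n$. For large $T$ the element $cfc^{-1}$ is fine. Hence $\nu(f)\le C_0+n2^nC_2$. ∎

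**Lemma 4.2.** *The arc property holds if $M=S^n$, and also if $n\ge4$ and $\pi_1(M)$ is finite.*

*Proof.* On $S^n$, fix a ball $O$ of diameter less than $\varepsilon$, a closed disc $E\subset O$ of dimension $n$, and $g_0\in G$ with $\operatorname{diam}g_0(S^n\setminus E)<\varepsilon$. Any finite union of arcs misses a small disc in $O$. So an element of $G(O)$ moves it off $E$. Now apply $g_0$.

For the second case, let $\alpha:J\to M$ be an embedding of a finite disjoint union of closed intervals. Fix a partition of unity $\rho_i$ subordinate to the cover. Fix $\eta>0$ such that $U_i$ contains the closed $\eta$-neighbourhood of $\operatorname{supp}\rho_i$.

*A homotopy of bounded width* (compare [CS]). Triangulate the compact universal cover $\widetilde M$ by simplices of diameter less than $\eta$. Fix a null-homotopy of the inclusion of its 1-skeleton.

Lift $\alpha$ to $\widetilde M$ and push it into the 1-skeleton by simplicial approximation, so that each point moves within one simplex. Then apply the fixed null-homotopy, which is uniformly continuous, and project to $M$. We obtain a homotopy $a:J\times[0,L]\to M$ from $\alpha$ to a constant map such that
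$$\operatorname{diam}a(\{x\}\times[l,l+1])<\eta\qquad(x\in J,\ 0\le l<L).$$
The integer $L$ does not depend on $\alpha$.

*Localization.* For $0\le l<L$ and $0\le i\le N$ define
$$\gamma_{Nl+i}(x)=a\Big(x,\ l+\sum_{j\le i}\rho_j(a(x,l))\Big).$$
Then $\gamma_0=\alpha$ and $\gamma_{NL}$ is constant. For $q=Nl+i$ with $i\ge1$, the maps $\gamma_{q-1}$ and $\gamma_q$ agree outside the compact set $S_q=\{x:a(x,l)\in\operatorname{supp}\rho_i\}$. Both send $S_q$ into $U_i$.

*Realization by isotopies.* We show by induction that $\gamma_q$ is a uniform limit of maps $g\circ\alpha$, where $g$ is a product of $q$ elements of $\bigcup_iG(U_i)$.

Choose a smooth $\lambda:J\to[0,1]$ equal to $1$ on $S_q$ and supported in $\gamma_{q-1}^{-1}(U_i)\cap\gamma_q^{-1}(U_i)$. Let $\beta=g\circ\alpha$ be very close to $\gamma_{q-1}$, and let $\gamma'$ be smooth and very close to $\gamma_q$. Using $U_i\cong\mathbb R^n$, put
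$$\beta_t=(1-t\lambda)\beta+t\lambda\gamma'$$
on $\operatorname{supp}\lambda$, and $\beta_t=\beta$ elsewhere. Then $\beta_1$ is close to $\gamma_q$.

Since $n\ge4$, a generic one-parameter family of curves consists of embeddings. So a small perturbation, trivial at $t=0$ and outside a compact subset of $\beta^{-1}(U_i)$, makes $\beta_t$ an isotopy. All of its motion takes place in $U_i$. The isotopy extension theorem realizes it by an element of $G(U_i)$, which completes the induction.

Taking $q=NL$ gives the arc property. ∎

The converse direction uses the familiar displacement obstruction, as in [MR].

**Lemma 4.3.** *Suppose $\pi_1(M)$ is infinite and $\eta$ is less than the injectivity radius. Then there is no $r$ such that every element of $G$ is a product of $r$ homeomorphisms uniformly $\eta$-close to the identity.*

*Proof.* Fix $\tilde x,\tilde y\in\widetilde M$ over distinct points $x,y$. The number $\Delta(\varphi)=\operatorname{dist}(\tilde\varphi\tilde x,\tilde\varphi\tilde y)$ does not depend on the lift $\tilde\varphi$. For a product as in the statement, $\Delta(\varphi)\le\Delta(\mathrm{id})+2r\eta$.

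Since $n\ge2$, we can push $y$ around a loop in any homotopy class while keeping $x$ fixed. So $\Delta$ takes all the values $\operatorname{dist}(\tilde x,\gamma\tilde y)$ with $\gamma\in\pi_1(M)$. These are unbounded. ∎

**Proof of Theorem C.** By Lemma 4.3, each of properties 2 and 3 implies property 1.

Assume property 1. Refine the given cover to a finite cover by balls $U_i$, and let $\nu$ be the word length with respect to $\bigcup_iG(U_i)$. Lemma 4.2, Proposition 4.1 and Theorem B show that $\nu$ is bounded. This is property 2.

Applied to a cover by small balls, property 2 gives $G\subset\mathcal V^N$ for some $N$. To deduce property 3, it remains to check that $G$ is dense in $\mathrm{Homeo}_0(M)$ for $n\ge5$.

By the Edwards–Kirby fragmentation theorem [EK], it suffices to approximate a homeomorphism compactly supported in a chart $\mathbb R^n$. Such a homeomorphism is isotopic to the identity by the Alexander trick. For $n\ge5$ it is therefore a uniform limit of compactly supported diffeomorphisms [Mü]. For such a diffeomorphism $f$, put $f_\lambda(x)=\lambda f(x/\lambda)$. Then $ff_\lambda^{-1}\in G(\mathbb R^n)$, and $ff_\lambda^{-1}\to f$ uniformly as $\lambda\to0$. ∎

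## 5. The Sobolev diameter: proof of Theorem A

Let $\nu=d_{s,p}(\mathrm{id},\cdot)$, where $s\ge0$ and $\theta:=1+n/p-s>0$. Call an open set $O$ *$\eta$-cheap* if $\nu\le\eta$ on $G(O)$.

The first lemma uses the contraction idea of [BM]. We contract by a field supported in a larger ball, which makes the argument work for all $\theta>0$.

**Lemma 5.1.** *For every $\eta>0$, all open sets of sufficiently small diameter are $\eta$-cheap.*

*Proof.* Work in a chart. Let $Z$ be a vector field supported in $\{|x|<2\}$ with $Z(x)=-x$ for $|x|\le1$, and put $Z_\lambda=\lambda Z(\cdot/\lambda)$.

For $r\le1$, the flow $c_t$ of the time-dependent field $Z_{re^{-t}}$ equals $x\mapsto e^{-t}x$ on $\{|x|\le r\}$. By (S2), for all $t\ge0$,
$$\nu(c_t)\le C\int_0^\infty(re^{-\tau})^\theta\,d\tau=Cr^\theta/\theta .$$

If $f\in G(\{|x|<r\})$, then $c_tfc_t^{-1}(x)=e^{-t}f(e^tx)$. By (S2) again, $\nu(c_tfc_t^{-1})\le C_fe^{-\theta t}\to0$. Now (1) gives $\nu(f)\le2Cr^\theta/\theta$. Compactness of $M$ finishes the proof. ∎

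So Section 4 applies to $\nu$. The next lemma uses the travelling wave of [BBHM].

**Lemma 5.2.** *Suppose $sp\le n$. Then $\nu$ has the arc property, and every arc has an $\eta$-cheap neighbourhood for every $\eta>0$.*

*Proof.* Choose coordinates near an arc in which it is the segment $[0,1]e_1$. For small $\tau>0$, take $\chi$ as in (S3), supported in $\{|x|<\tau\}$. Let $g$ be the flow map of
$$u_t(x)=\chi(x-te_1)\,e_1,\qquad 0\le t\le1-\tau .$$
This flow preserves the $x_1$-axis and its order. It carries $0$ to $(1-\tau)e_1$ and fixes $e_1$. So $g$ maps the arc onto $[1-\tau,1]e_1$.

Moreover, $\nu(g)\le C\|\chi\|_{s,p}$ is as small as we like, and $g$ is supported as close to the arc as we like. Treating disjoint arcs separately gives the arc property with $C_1=1$. The second assertion follows from Lemma 5.1 and (1). ∎

**Proof of part 1 for $n\ge3$.** Combine Lemma 5.2, Proposition 4.1 and Theorem B.

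**Proof of part 1 for $n=2$.** Here Theorem B is unavailable, and we use the full strength of Lemma 5.2.

Fix a smooth triangulation with triangles of diameter less than $\varepsilon$. Fix disjoint open discs $D_v$ around the vertices, also of diameter less than $\varepsilon$. Let $Z$ be the set of barycentres of the triangles. Let $\pi$ be the radial retraction of $M\setminus Z$ onto the 1-skeleton.

Let $\varphi\in G$ be the endpoint of an isotopy $\varphi_t$ with generating field $X_t$. Take $\chi$ equal to $1$ near $Z$. The flow $g_t$ of $(\chi\circ\varphi_t^{-1})X_t$ agrees with $\varphi_t$ near $Z$. By (S1) and (S3), we can choose $\chi$ so that $\nu(g_1)\le1$. It remains to bound $\nu(\psi)$ for $\psi=g_1^{-1}\varphi\in G(M\setminus Z)$.

By fragmentation, $\psi=f_1\cdots f_r$, where the support $S_i$ of each $f_i$ lies in $\pi^{-1}(D_v)$ for a vertex $v$, or in $\pi^{-1}(e)$ for an open edge $e$.

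Choose a fine element $\sigma_0\in G(\bigcup_v D_v)$ that contracts the sets $\pi(S_i)$ of the first kind into $(1/r)$-cheap neighbourhoods of the vertices. For sets of the second kind, $\sigma_0\pi(S_i)$ lies in an arc. So by Lemma 5.2, every $\sigma_0\pi(S_i)$ has a $(1/r)$-cheap neighbourhood $O_i$.

Pushing radially outwards inside the open triangles gives fine elements $\sigma_1$ that approximate $\pi$ uniformly on $\bigcup_iS_i$ as closely as we wish. Choose one such that $\sigma=\sigma_0\sigma_1$ maps each $S_i$ into $O_i$. Then
$$\nu(\sigma\psi\sigma^{-1})\le\sum_{i=1}^r\nu(\sigma f_i\sigma^{-1})\le1 .$$
By (1), $\nu(\varphi)\le2+4C_0$.

**Proof of part 2.** For $n\ge4$ and finite $\pi_1(M)$, finiteness follows from Lemma 5.1 and Theorem C. For $S^2$ and $S^3$, it follows from Lemma 4.2, Proposition 4.1 and the boundedness of $|\cdot|$ on spheres [BIP].

Conversely, suppose $sp>n$ and the diameter is finite. Since $W^{s,p}\subset C^0$, cutting paths into short pieces shows that, for each $\eta>0$, every element of $G$ is a product of boundedly many elements uniformly $\eta$-close to the identity. By Lemma 4.3, $\pi_1(M)$ is finite.

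It remains to exclude $\mathbb{RP}^2$. On a surface, $G$ is dense in $\mathrm{Homeo}_0(M)$, so the previous paragraph would make $\mathrm{Homeo}_0(\mathbb{RP}^2)$ coarsely bounded. Every conjugation-invariant norm on this group is bounded on the homeomorphisms supported in a fixed disc, since each of them is a commutator in a slightly larger, displaceable disc. By [EK], the norm is then bounded near the identity, and hence everywhere. This contradicts Böke's theorem [Bö] that $\mathrm{Homeo}_0(\mathbb{RP}^2)$ has an unbounded conjugation-invariant norm. ∎

## 6. Incompressible flows: proof of Theorem D

For $s\ge0$, nondegeneracy is immediate. Any volume-preserving isotopy with generating field $X_t$ satisfies
$$\int_M\operatorname{dist}(x,\varphi_1(x))\,d\mu\le\int_0^1\|X_t\|_{L^1}\,dt .$$
By monotonicity of the norms in $s$, we may therefore assume $r:=s+1\in(0,1)$.

### Nondegeneracy for $rp>m$

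Let $\varphi\neq\mathrm{id}$ lie in $\mathrm{Symp}_0(M,\omega)$. It displaces a small Darboux ball $B$. Action-angle coordinates give a relatively compact region $T^m\times\Omega\subset B$, with $\Omega$ a cube, foliated by Lagrangian tori $L_I$, $I\in\Omega$.

Let $e(L_I)$ be the displacement energy. This is the infimum of $\int_0^1\operatorname{osc}F_t\,dt$ over Hamiltonians $F$ whose time-one map displaces $L_I$. It is upper semicontinuous in $I$. It is positive by Chekanov's theorem [Ch], which holds for every closed Lagrangian submanifold of a closed symplectic manifold.

Let $\varphi_t$ be any symplectic isotopy from the identity to $\varphi$, with generating field $X_t$. By the Hodge decomposition of $\iota_{X_t}\omega$ and elliptic regularity, $X_t$ has a Hamiltonian $H_t$ on $B$ with
$$\|H_t\|_{W^{r,p}(T^m\times\Omega)}\le C\|X_t\|_{s,p}.$$
The Fubini property of $W^{r,p}$ [Tr2] states that
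$$\int_\Omega\|H\|^p_{W^{r,p}(L_I)}\,dI\le C\|H\|_{W^{r,p}(T^m\times\Omega)}^p.$$
Since $rp>m$, we have $W^{r,p}(T^m)\subset C^0$. Therefore
$$\int_\Omega\max_{L_I}|H_t|\,dI\le C\|X_t\|_{s,p}.\tag{5}$$

Next we show that only the values of $H_t$ on $L_I$ matter; compare Usher [U]. Let $\chi\in C_c^\infty(B,[0,1])$ equal $1$ near $L_I$. Let $\psi_t$ be the flow of the symplectic field $X_t-X_{\chi H_t}$. This flow fixes $L_I$.

The isotopy $\psi_t^{-1}\varphi_t$ is generated by the Hamiltonian $(\chi H_t)\circ\psi_t$, and its time-one map displaces $L_I$. Shrinking the support of $\chi$ to $L_I$ gives
$$e(L_I)\le2\int_0^1\max_{L_I}|H_t|\,dt .$$
Integrating over $I$ and using (5),
$$0<\int_\Omega e(L_I)\,dI\le C\int_0^1\|X_t\|_{s,p}\,dt .$$
The constant does not depend on the isotopy, so $d_{s,p}(\mathrm{id},\varphi)>0$.

### Vanishing

Write $\nu=d_{s,p}(\mathrm{id},\cdot)$. We use the criterion of [EP, BHP]: it suffices to displace one fixed set $E$ with nonempty interior at arbitrarily small cost.

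Here is the argument. By (S1), $\nu(fgf^{-1})\le C_f\nu(g)$, so $\{\nu=0\}$ is a normal subgroup. Take noncommuting elements $f,g$ supported in $E$. If $\psi$ displaces $E$, then $[f,g]=[[f,\psi],g]$, and so
$$\nu([f,g])\le(1+C_f)(1+C_g)\,\nu(\psi).$$
Thus the normal subgroup is nontrivial. The Hamiltonian group and the exact volume-preserving group are simple, by theorems of Banyaga and Thurston [Ba]. Hence $\nu\equiv0$.

Both constructions below use the interpolation inequality
$$\|H\|_{r,p}\le C\|H\|_{C^0}^{1-r}\|H\|_{C^1}^r.\tag{6}$$
We rescale a chart so that it contains a large fixed box on which $\omega$, or $\mu$, is a constant multiple of the standard form.

**The symplectic case, $rp\le m$.** Use coordinates $(x,y)\in\mathbb R^m\times\mathbb R^m$. Normalize Hamiltonians so that $\dot x=\partial_yH$ and $\dot y=-\partial_xH$. Let $E=\{|x|\le1,\ |y|\le1\}$. We first displace all of $E$ except thin neighbourhoods of finitely many Lagrangian planes, and then move those neighbourhoods.

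Fix $\varepsilon\in(0,1)$. By (S3) in dimension $m$, there is $\chi\in C_c^\infty(\{|y|<3\})$, equal to $1$ near the finite set $\varepsilon\mathbb Z^m\cap\{|y|\le2\}$, with $\|\chi\|_{W^{r,p}(\mathbb R^m)}\le\varepsilon$.

Let $\Lambda$ be obtained by rounding the corners of $\operatorname{dist}(\cdot,2\varepsilon\mathbb Z)$, with $|\Lambda|\le\varepsilon$ and $|\Lambda'|\le1$. Put $h(y)=4\sum_i\Lambda(y_i)$. If the rounding is confined close enough to $\varepsilon\mathbb Z$, then at each $y$ with $|y|\le1$, either $|\nabla h(y)|\ge4$ or $\chi=1$ near $y$.

First flow for unit time by the Hamiltonian $\beta h$, where $\beta$ is a fixed cutoff equal to $1$ near $\{|x|\le1+4\sqrt m,\ |y|\le1\}$. By (6), this costs at most $C\varepsilon^{1-r}$. It sends $(x,y)\in E$ to $(x',y)$, where $x'=x+\nabla h(y)$. So either $|x'|\ge3$ or $\chi=1$ near $y$.

Next, fix $F\in C_c^\infty(\{|x|<3\})$, independent of $\varepsilon$, with $F(x)=3x_1$ near $\{|x|\le1\}$. Flow for unit time by the Hamiltonian
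$$F(x)\,\chi\big(y+t\nabla F(x)\big).$$
This is $F(x)\chi(y)$ composed with a fixed smooth family of diffeomorphisms, so the cost is at most $C\varepsilon$.

This second flow fixes the points with $|x'|\ge3$. It sends each remaining point $(x',y)$ of the image of $E$ to $(x',y-\nabla F(x'))$. That point lies outside $E$: either $|x'|>1$, or its second coordinate is $y-3e_1$, which has length at least $2$.

So $E$ is displaced at cost $O(\varepsilon^{1-r})$.

**The volume-preserving case, $n\ge3$.** Let $E$ be the closed unit ball, and let $\beta$ be a fixed cutoff equal to $1$ on $\{|x|\le5\}$. Put
$$a=3\varepsilon\beta\sin(x_3/\varepsilon),\qquad b=-3\varepsilon\beta\cos(x_3/\varepsilon),$$
$$X=(\partial_3a,\ \partial_3b,\ -\partial_1a-\partial_2b,\ 0,\dots,0).$$
The field $X$ is exact and divergence-free. By (6),
$$\|X\|_{s,p}\le C(\|a\|_{r,p}+\|b\|_{r,p})\le C\varepsilon^{1-r}.$$
On $\{|x|<5\}$ it equals $3(\cos(x_3/\varepsilon),\sin(x_3/\varepsilon),0,\dots,0)$. Its time-one map moves every point of $E$ a distance $3$ along a straight line, so it displaces $E$. ∎
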